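\documentclass[12pt,letterpaper,reqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title{Explosion despite additive noise\\ for the 3D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
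We prove that a spatially regular additive noise, of whatever intensity, does not prevent explosion for the three-dimensional Euler equations. There are deterministic initial data in the local well-posedness class $B^1_{\infty,1}\subset C^1$ whose solutions explode with probability arbitrarily close to one. No symmetry is imposed, and a single datum explodes for all forces in a given ball. For a non-degenerate noise, the data which explode with positive probability are dense.
\end{abstract}

\section{Introduction and main result}

Classical solutions to the three-dimensional incompressible Euler equations can explode in finite time \cite{Elg,OAI}. We ask whether a random force removes this phenomenon, and we answer in the negative. On $\T^3=\R^3/(2\pi\mathbb Z)^3$, consider
\begin{align}
du+\Pi(u\cdot\nabla u)\,dt=dZ,\label{eq:SPDE}
\end{align}
where $\Pi$ is the Leray projector. We read this equation path by path, as
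\begin{align}
u(t)=u_0+Z(t)-\int_0^t\Pi(u\cdot\nabla u)\,ds.\label{eq:path}
\end{align}
The symbols $H^s$ and $\cB=B^1_{\infty,1}$ stand for the Sobolev and Besov spaces of divergence-free fields with zero mean. Recall that $C^{1,\alpha}\subset B^1_{\infty,1}\subset C^1$ for $\alpha>0$.

\begin{assumption}\label{hp}
We are given $T>0$ and $\gamma\in(0,1)$. The process $Z$ starts from $0$ and has paths in $C^\gamma([0,T];H^{10})$.
\end{assumption}

Wiener processes and fractional Brownian motions in $H^{10}$ are covered, with any intensity and with finitely or infinitely many modes. For $u_0\in\cB$, equation \eqref{eq:path} has a unique maximal solution, continuous with values in $\cB$ (see Section \ref{sec:PDE}). We call $\tau>0$ its explosion time. On the event $\{\tau\le T\}$ one has $\int_0^\tau\|\nabla u\|_\infty\,dt=\infty$.

\begin{theorem}\label{thm:main}
Let Assumption \ref{hp} hold. For every $\delta>0$ there is a deterministic $u_0\in\cB$ such that $\bP\{\tau\le T\}\ge1-\delta$.
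\end{theorem}

The theorem follows at once from a deterministic stability statement, by taking $R$ so large that $\bP\{\|Z\|_{C^\gamma([0,T];H^{10})}>R\}\le\delta$.

\begin{theorem}\label{thm:stable}
For all $T,R>0$ and $\gamma\in(0,1)$, there is $u_0\in\cB$ such that the solution to \eqref{eq:path} has $\tau\le T$ for \emph{every} path $Z$ with $\|Z\|_{C^\gamma([0,T];H^{10})}\le R$.
\end{theorem}

Here $Z(0)$ need not vanish. So the explosion persists under all perturbations, of the force and of the initial datum, in a ball of arbitrarily large radius. Moreover $Z$ may depend on the solution. For instance, let $dZ=\Sigma(t,u)\,dW$, with $\Sigma$ bounded in the Hilbert--Schmidt norm with values in $H^{10}$. By the Kolmogorov criterion, Theorem \ref{thm:main} holds for this nonlinear noise too, with a datum depending only on $T$, $\delta$ and the bound on $\Sigma$. Similarly, no feedback control bounded by a given constant in $L^2(0,T;H^{10})$ saves the corresponding datum.

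The datum above is large. If the noise is non-degenerate, it can start the explosion by itself, from data arbitrarily close to any given one, the fluid at rest included.

\begin{theorem}\label{thm:dense}
Let $Z$ be a Wiener process in $H^{10}$ whose covariance is of trace class and injective. For every $T>0$, the data $u_0$ with $\bP\{\tau\le T\}>0$ are dense in $\cB$.
\end{theorem}

The idea is as follows. Along one particle trajectory, a high-frequency wave obeys a linear ODE and adds a shear to the velocity gradient. A strong shear can amplify a second, much shorter wave, which becomes a stronger shear, and so on. Each wave must be aimed with a precision that any fixed noise destroys, so the right wave depends on the whole path $Z$. However, by compactness, finitely many waves serve all the paths in a ball. We put all of them in the initial datum, at different places. Since they have disjoint supports and a common frequency, together they cost no more in $\cB$ than one alone. The noise then only decides \emph{where} the cascade takes place.

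For ODEs, additive noise can prevent explosion when the exploding trajectories are exceptional and the noise pushes the solution off them \cite{Sch,AKM,HM}. When all directions may be explosive, Maurelli \cite{Mau} obtains non-explosion by a superlinear Stratonovich noise. This second approach has been carried over to the Euler equations in \cite{BMX,Bag}, with a noise that is superlinear in a norm controlling $\|\nabla u\|_\infty$. Noises of transport type delay or suppress explosion with high probability in several fluid models \cite{FL,Agr,JR}. For additive noise, the local theory of the 3D Euler equations is in \cite{Kim,GHV}, and to our knowledge it was not known whether classical solutions can explode. Theorem \ref{thm:stable} says that the first mechanism is not available in $\cB$: regular perturbations do not move the solution off the exploding set. Explosion with positive probability under additive noise was known for other models, such as the focusing Schr\"odinger equation \cite{dBD} and a dyadic model \cite{Rom}. The control argument in Section \ref{sec:dense} is in the spirit of \cite{dBD}.

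Without noise, explosion is known for $C^{1,\alpha}$ data \cite{Elg,CMZZ}, for smooth data in the presence of a boundary \cite{CH}, and recently for smooth data on $\R^3$ \cite{OAI,Zhe}; see also \cite{ABC}. The stability results \cite{EGM,CH} hold within symmetry classes, which a generic noise does not preserve, and the exposition \cite{Zhe} of \cite{OAI} notes that stability is not established there.

The work closest to ours is \cite{OAI}, which continues the layer constructions of \cite{CMZ,CMZZ}. From it we take the amplification mechanism of Section \ref{sec:ODE}: the parameters $a$ and $\beta$, the scaled wave equations, and the use of a one-sided bound on the pressure Hessian to control the history of a wave. The wave ODE itself is classical \cite{CC,LH}, and so is the ansatz of Section \ref{sec:PDE} (see \cite{Che}). What we add is a version of the mechanism that holds on open sets of velocity gradients which are only H\"older continuous in time, and the use of many waves at once to handle all the paths of the noise. No result of \cite{OAI} is used in the proofs.

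Our method has a price in regularity. The frequencies of the waves are chosen without quantitative control, so we obtain data in $\cB$ but not in $C^{1,\alpha}$ or $C^\infty$. We do not know whether Theorem \ref{thm:main} holds in these smaller classes. Transport noise is not treated here.

\section{Amplification along one trajectory}\label{sec:ODE}

This section concerns ODEs only. A path of trace-free $3\times3$ matrices $M(t)$ plays the role of the velocity gradient seen by a particle. We show that, if $M$ contains a strong shear in a suitable position, then a wave which is initially tiny produces a much stronger shear, again in such a position.

Matrices carry the operator norm, and $(b\otimes k)v=(k\cdot v)b$. A \emph{Kelvin wave} of $M$ is a solution $(k,b)$ to
\begin{align}
k'=-M^Tk,\qquad b'=-Mb+2\,\frac{k\cdot Mb}{|k|^2}\,k,\qquad k\ne0,\quad k\cdot b=0.\label{eq:Kelvin}
\end{align}
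The constraint $k\cdot b=0$ is preserved in time, and $|k|$, $|b|$ have logarithmic derivatives at most $|M|$ in absolute value. The pair $(k,b)$ is also a Kelvin wave of $M\pm b\otimes k$, and
\begin{align}
(b\otimes k)'+(M+b\otimes k)^2-M^2=2\,\frac{k\cdot Mb}{|k|^2}\,k\otimes k.\label{eq:Hess}
\end{align}
Let $F$ solve $F'=MF$, $F(0)=I$. Then $\det F=1$, $|F^{-1}|\le|F|^2$ and $k=F^{-T}k(0)$. The \emph{displacement} of the wave is the solution to $\eta'=M\eta+b$, $\eta(0)=0$. It satisfies $\eta\cdot k=0$, and one checks by differentiation that the fundamental matrix of $M+b\otimes k$ is
\begin{align}
F+\eta\otimes k(0),\qquad \eta(t)=F(t)\int_0^tF^{-1}b\,ds.\label{eq:newF}
\end{align}
If $b\neq0$, the \emph{frame} of the wave is $e_1=b/|b|$, $e_2=k/|k|$, $e_3=e_1\times e_2$.

Fix $\mu\in(0,1)$, $K\ge2$ and $\ell\in[0,1]$. For $n\ge0$ put
\begin{align*}
X_{n+1}=X_n^2,\qquad \sigma_n=\exp(X_n^{1/4}),\qquad G_n=\exp(X_n^{1/5}),\qquad h_n=\sigma_n^{-1/3}.
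\end{align*}
Throughout, $X_0$ is larger than a constant depending only on $\mu$ and $K$. Let $\cM$ be the space of trace-free matrix paths of class $C^\mu$ on $[-\ell,2h_0]$. The case $\ell>0$ is needed only in Section \ref{sec:dense}.

\begin{definition}\label{def:G}
A path $M\in\cM$ belongs to $\cG_n$ if there are a time $t_n\in[h_0,2h_0-h_n]$, a Kelvin wave $(k,b)$ of $M$ and a matrix path $L$, with $M-L$ of class $C^1$ on $I_n=[0,t_n+h_n]$, such that the following holds for
\begin{align*}
A=M-b\otimes k,\qquad \Theta=(M-L)'+M^2 .
\end{align*}
\begin{itemize}
\item[(a)] $|b||k|>\sigma_n/2$ at time $t_n$. On $I_n$, $|b||k|<2\sigma_n$ and $|F|<\sigma_n^2$. Moreover $\|A\|_{C^\mu(I_n)}<G_n$.
\item[(b)] At time $t_n$, the numbers $a=e_2\cdot Ae_1$ and $\beta=(e_3\cdot Ae_1)/a$ satisfy
\[|a-1|<\tfrac12-2^{-n-2},\qquad \tfrac14<\beta X_n^2<4.\]
\item[(c)] On $I_n$, $|L|<K-2^{-n}$, $|\Theta|<\sigma_nG_n$, and $e\cdot\Theta e>-K+2^{-n}$ for all unit vectors $e$.
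\item[(d)] $\int_{-\ell}^0|M|\,dt<2-2^{-n}$.
\end{itemize}
\end{definition}

One should think of $\Theta$ as minus the pressure Hessian, while $L$ collects the part of $M$ which is rough in time.

The set $\cG_n$ is open in $\cM$. Indeed, for $\tilde M$ close to $M$, keep $t_n$, take the Kelvin wave of $\tilde M$ with the same values at $t_n$, and take $\tilde L=L+\tilde M-M$. The wave changes little in $C^1$, and $\tilde\Theta=\Theta+\tilde M^2-M^2$. Note also that
\begin{align}
\sup_t|M(t)|\ge\sigma_n/4,\qquad\forall M\in\cG_n.\label{eq:large}
\end{align}

\begin{lemma}\label{lem:start}
Let $A$ be a trace-free path with $\|A\|_{C^\mu([0,2h_0])}\le K_0$, and take $K=K_0^2+2$. Suppose that, in some positively oriented orthonormal basis,
\begin{align}
A(0)e_1\in e_2+X_0^{-2}e_3+\R e_1 .\label{eq:aim}
\end{align}
Let $(k,b)$ be the Kelvin wave of $A$ with $k(0)=e_2$, $b(0)=\sigma_0e_1$. If $M\in\cM$ equals $A+b\otimes k$ on $[0,2h_0]$ and $\int_{-\ell}^0|M|\,dt<1$, then $M\in\cG_0$.
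\end{lemma}

\begin{proof}
Take $t_0=h_0$ and $L=A$. On $[0,2h_0]$, the ratio $|b||k|/\sigma_0$ and the entries of $A$ in the frame of the wave vary by $O(h_0^\mu)$, which is much less than $X_0^{-2}$. This and \eqref{eq:newF} give (a) and (b), and also $k\cdot Ab>0$. By \eqref{eq:Hess}, $\Theta=A^2+2(k\cdot Ab)\,k\otimes k/|k|^2$, which gives (c).
\end{proof}

\begin{proposition}\label{prop:step}
Every $M\in\cG_n$ has a Kelvin wave $(\xi,v)$ such that $M+v\otimes\xi\in\cG_{n+1}$ and $|v||\xi|\le e^{-X_n/5}$ at time $-\ell$.
\end{proposition}

\begin{proof}
Write $X=X_n$, $G=G_n$, $\sigma(t)=|b(t)||k(t)|$ and $\sigma=\sigma(t_n)$. Constants $C$ depend only on $\mu$ and $K$. We call a quantity \emph{tame} if it is bounded by $G^C$; all powers of $X$ are tame. The letter $\nu$ denotes any quantity bounded by $\sigma^{-\kappa}$, for some $\kappa>0$ depending only on $\mu$. As $X_0$ is large, a tame multiple of $\nu$ is again of the form $\nu$.

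We work in the moving frame of $(k,b)$, where $M=A+\sigma(t)e_1\otimes e_2$, and we put $A_{ij}=e_i\cdot Ae_j$. Since $(k,b)$ is a Kelvin wave of $A$,
\begin{align}
e_1'=A_{21}e_2-A_{31}e_3,\quad e_2'=-A_{21}e_1-A_{23}e_3,\quad e_3'=A_{31}e_1+A_{23}e_2.\label{eq:frame}
\end{align}
By (a), for $|t-t_n|\le h_n$ we have
\begin{align}
\sigma(t)=\sigma(1+\nu),\qquad A_{21}(t)=a+\nu,\qquad A_{31}(t)=a\beta+\nu.\label{eq:frozen}
\end{align}
This is the only use of the time regularity of $A$. We rescale by
\begin{align*}
\eps=\sqrt{a/\sigma},\qquad s=\frac a\eps\,(t-t_n),\qquad y=\sqrt\beta\,s .
\end{align*}
Let $s_*$ and $t_{n+1}$ be the values of $s$ and $t$ at which $y=X^2$. Then $s_*\le2X^3$, so $t_{n+1}+h_{n+1}\le t_n+h_n$, and \eqref{eq:frozen} holds for $-1\le s\le s_*$.

\textbf{First part: the scaled equations.} Let $\xi'=-M^T\xi$ with $\xi(t_n)=e_3(t_n)$. By \eqref{eq:frame}, its components satisfy
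\begin{align*}
\xi_1'=-A_{11}\xi_1-2A_{31}\xi_3,\qquad \xi_2'=-\sigma(t)\xi_1+O(G|\xi|),\qquad \xi_3'=O(G|\xi|).
\end{align*}
Write $\xi=\eps Pe_1+Qe_2+He_3$. Up to errors $\nu(|P|+|Q|+|H|)$, the system reads $P_s=-2\beta H$, $Q_s=-P$, $H_s=0$. The latter system is nilpotent, so its propagator is tame on $[-1,s_*]$. Duhamel's formula gives
\begin{align}
P=-2\beta s+\nu,\qquad Q=y^2+\nu,\qquad H=1+\nu,\qquad -1\le s\le s_*.\label{eq:xi}
\end{align}

Now let $(\xi,v)$ be any Kelvin wave, and write $v=Ve_1+\eps Ue_2+\eps Ye_3$. The constraint is $PV+QU+HY=0$, so $|Y|$ is at most a tame multiple of $|U|+|V|$. Consequently
\begin{align}
\xi\cdot Mv=a\big[-2\beta sU+(y^2+\beta)V\big]+\nu(|U|+|V|).\label{eq:xiMv}
\end{align}
With $\lambda=\xi\cdot Mv/|\xi|^2$, equations \eqref{eq:Kelvin} and \eqref{eq:frame} give
\begin{align*}
v_1'&=-\sigma(t)v_2+2\lambda\xi_1+O(G|v|),\\
v_2'&=-2A_{21}v_1+2\lambda\xi_2+O\big(G(|v_2|+|v_3|)\big).
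\end{align*}
Therefore, up to errors $\nu(|U|+|V|)$,
\begin{align}
V_s=-U,\qquad U_s=-2V+\frac{2y^2}{1+y^4}\big[-2\beta sU+(y^2+\beta)V\big].\label{eq:UV}
\end{align}

\textbf{Second part: the choice of $v$.} We need an amplitude which is not too large before $t_n$ and which, at $t_n$, is not aligned with the decaying solution of \eqref{eq:UV}. Let $\eta$ be the displacement of $(\xi,v)$ and put
\[\psi=\eta'-L\eta=(M-L)\eta+v.\]
From $(M-L)'=\Theta-M^2$ we obtain
\begin{align}
\psi'=\Theta\eta-L\eta'+2\lambda\xi.\label{eq:psi}
\end{align}
No derivative of $L$ appears. As $\eta\cdot\xi=0$, condition (c) implies
\[(\eta\cdot\psi)'\ge\tfrac12|\psi|^2-4K^2|\eta|^2 .\]
Also $|\eta(t)|\le2\sqrt t\,\|\psi\|_{L^2(0,t)}$, because $|\eta'|\le|\psi|+K|\eta|$ and $t\le2h_0$ is small. Hence
\begin{align}
\eta(t_n)\cdot\psi(t_n)\ge\frac14\int_0^{t_n}|\psi|^2dt.\label{eq:coercive}
\end{align}
In particular $\eta(t_n)=0$ forces $v\equiv0$. So the linear map $v(0)\mapsto\eta(t_n)$ is a bijection from $\xi(0)^\perp$ onto $\xi(t_n)^\perp$, and we may choose $v$ such that $\eta(t_n)=-e_2(t_n)$. Put $\Lambda=|\psi(t_n)|$. By \eqref{eq:coercive},
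\begin{align}
\psi(t_n)\cdot e_2(t_n)\le0,\qquad\int_0^{t_n}|\psi|^2dt\le4\Lambda,\qquad\sup_{[0,t_n]}|\eta|^2\le\Lambda.\label{eq:past}
\end{align}

We claim that $\Lambda\le16\sigma^{4/5}$. On $J=[t_n-\sigma^{-4/5},t_n]$ we have $|s|\le1$. So \eqref{eq:xi} gives $|\xi_1|\le\eps$ and $1/2\le|\xi|\le2$, whence $|\lambda\xi|\le C\sigma^{1/2}|v|$. As $|v|\le|\psi|+C\sigma|\eta|$, equation \eqref{eq:psi} yields
\[|\psi'|\le C\sigma^{1/2}|\psi|+C\sigma^{3/2}|\eta|\quad\text{on }J.\]
Moreover $|\eta|\le2+2\sigma^{-4/5}\sup_J|\psi|$ on $J$. Thus
\[\sup_J|\psi-\psi(t_n)|\le C\sigma^{7/10}+C\sigma^{-1/10}\sup_J|\psi| .\]
If $\Lambda\ge\sigma^{4/5}$, it follows that $|\psi|\ge\Lambda/2$ on $J$. Then \eqref{eq:past} gives $\sigma^{-4/5}\Lambda^2/4\le4\Lambda$, and the claim is proved.

At time $t_n$ we have $v=\psi+\sigma e_1+(A-L)e_2$. By the claim and the sign in \eqref{eq:past}, $V=\sigma+O(\sigma^{4/5})$ and $-C\sigma^{4/5}\le\eps U\le CG$. Hence
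\begin{align}
V\ge\sigma/2,\qquad -U/V\ge-\tfrac12,\qquad|U|+|V|\le\sigma^2\qquad\text{at }s=0.\label{eq:init}
\end{align}
By \eqref{eq:past}, $\|v\|_{L^2(0,t_n)}\le C\sigma^2$. Since $|v|$ has logarithmic derivative $O(\sigma)$ and $t_n\ge1/\sigma$, we deduce $|v|\le\sigma^3$ on $[0,t_n]$. By \eqref{eq:UV} and \eqref{eq:init}, the same bound holds for $0\le s\le1$. Finally $|\xi(t)|\le|F(t)^{-1}||F(t_n)|\le\sigma_n^6$ on $I_n$. Altogether,
\begin{align}
|v||\xi|\le\sigma^{10}\qquad\text{from $t=0$ until $s=1$}.\label{eq:before}
\end{align}

\textbf{Third part: the amplification.} As long as $V>0$, put $r=-U/V$. By \eqref{eq:UV},
\begin{align*}
\frac{V_s}V=r+\nu(1+|r|),\qquad r_s=\frac{2-2\beta y^2-4\sqrt\beta\,y^3r}{1+y^4}-r^2+\nu(1+r^2).
\end{align*}
We change the unknown to
\begin{align}
\zeta=m\,(Dr+\sqrt\beta\,y),\qquad\text{where}\quad D=1+y^2,\quad m=\frac{1+y^4}{D^2}\in[\tfrac12,1].\label{eq:zeta}
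\end{align}
Substituting, we find
\begin{align}
D\zeta_s=2-\frac{\zeta^2}m+\beta\,\frac{1-4y^2+y^4}{D^2}+\nu(1+\zeta^2).\label{eq:Ric}
\end{align}
The third term on the right is at most $\beta$ in absolute value, and $\zeta(0)\ge-1/2$ by \eqref{eq:init}. The right-hand side of \eqref{eq:Ric} is at least $5/4$ when $|\zeta|\le1/2$, and at most $-\zeta^2/2$ when $\zeta\ge3$. Also $D\le1+\beta$ for $s\le1$. Hence $\zeta$ stays finite, $V$ stays positive, and
\begin{align*}
\zeta\ge-\tfrac12\ \text{ on }[0,1],\qquad\tfrac12\le\zeta\le3\ \text{ on }[1,s_*].
\end{align*}
For $y\ge10$ we have $m\ge0.98$. There the right-hand side of \eqref{eq:Ric} is at least $1/20$ if $\zeta^2\le1.9$, and at most $-1/20$ if $\zeta^2\ge2.1$. The integral of $ds/D$ over $10\le y\le X^2$ is of order $X$, hence large. So
\begin{align}
1.9\le\zeta(s_*)^2\le2.1 .\label{eq:zetaend}
\end{align}

We draw three consequences from the formula $r=(\zeta/m-\sqrt\beta y)/D$.

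First, $V(1)\ge V(0)/10\ge1$. Since $\beta^{-1/2}>X/2$,
\begin{align}
\log V(s_*)\ge\frac{\arctan X^2-\arctan\sqrt\beta}{2\sqrt\beta}-\frac12\log(1+X^4)-1\ge\frac X3 .\label{eq:gain}
\end{align}

Second, on $[1,s_*]$ we have $|v||\xi|=(1+\nu)V\sqrt{1+y^4}$. The logarithmic derivative of $V\sqrt{1+y^4}$ is
\[r+\frac{2\sqrt\beta\,y^3}{1+y^4}+\nu\ge\frac1{4D}+\nu>0.\]
Here we used $\sqrt\beta\,y\le1/4$ for $y\le1$, and $2y^3/(1+y^4)\ge y/D$ for $y\ge1$. So on this interval $|v||\xi|$ is at most $1+\nu$ times its final value.

Third, by \eqref{eq:xiMv},
\begin{align}
\xi\cdot Mv=aV\big[2\sqrt\beta\,yr+y^2+\beta+\nu\big]>0\qquad\text{on }[1,s_*],\label{eq:sign}
\end{align}
because $2\sqrt\beta\,yr\ge-2\beta y^2$.

\textbf{Fourth part: the new path is in $\cG_{n+1}$.} We multiply $v$ by the positive constant which makes $|v||\xi|=\sigma_{n+1}$ at time $t_{n+1}$. Recall that $\log\sigma_n=X^{1/4}$ and $\log\sigma_{n+1}=X^{1/2}$. By \eqref{eq:before} and \eqref{eq:gain}, after this normalization
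\begin{align}
|v||\xi|\le e^{-X/4}\qquad\text{from $t=0$ until $s=1$}.\label{eq:tiny}
\end{align}
By (d), $|v||\xi|\le e^{4-X/4}$ on $[-\ell,0]$. This gives the bound at time $-\ell$, and (d) at level $n+1$.

For the other conditions we use the time $t_{n+1}$, the wave $(\xi,v)$ and the same $L$. The new $A$ is $M$, and $I_{n+1}\subset I_n$. We have $\|M\|_{C^\mu(I_n)}\le C\sigma G<G_{n+1}$. Therefore, on $[t_{n+1},t_{n+1}+h_{n+1}]$, both $|v||\xi|/\sigma_{n+1}$ and $\xi\cdot Mv/(|\xi||v|)$ vary by at most $CG_{n+1}^2h_{n+1}^\mu$, which is small. In particular $|v||\xi|<2\sigma_{n+1}$ on $I_{n+1}$. By \eqref{eq:newF}, the new fundamental matrix is bounded by $C\sigma_n^8\sigma_{n+1}<\sigma_{n+1}^2$. So (a) holds.

We turn to (b). At $s=s_*$ we have $y=X^2=X_{n+1}$ and $r=O(1/y)$. By \eqref{eq:sign}, the new value of $a$ is
\[a_+=\frac{\xi\cdot Mv}{|\xi||v|}=a\,\big(1+O(X^{-4})\big),\]
which is within the required range. For the new value $\beta_+$ we have $a_+\beta_+=(v\times\xi)\cdot Mv/(|v|^2|\xi|)$. In the old frame, \eqref{eq:frozen}, \eqref{eq:xi} and the constraint give
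\begin{align*}
\frac{Mv}V&=\Big(-\frac a\eps(r+\nu),\ a+\nu,\ a\beta+\nu\Big),\\
\frac{v\times\xi}V&=\Big(-\eps\big((1+y^4)r+2\sqrt\beta\,y^3+\nu\big),\ -1+\nu,\ y^2+\nu\Big).
\end{align*}
Hence
\[a_+\beta_+=\frac{a}{\sqrt{1+y^4}}\Big[r^2+\big(y^2r+\sqrt\beta\,y\big)^2-1\Big]+\nu .\]
By \eqref{eq:zeta}, $y^2r+\sqrt\beta\,y=\zeta/m-r$. So \eqref{eq:zetaend} shows that the bracket lies in $[0.8,1.2]$, and $1/2<\beta_+X_{n+1}^2<2$.

It remains to check (c). By \eqref{eq:Hess}, $\Theta$ is increased by $2(\xi\cdot Mv)\,\xi\otimes\xi/|\xi|^2$. This matrix is nonnegative from $s=1$ until $t_{n+1}+h_{n+1}$, by \eqref{eq:sign} and $a_+>1/2$. At earlier times its norm is at most $C\sigma e^{-X/4}<2^{-n-1}$, by \eqref{eq:tiny}. Finally, on $I_{n+1}$ the new $\Theta$ is bounded by $C\sigma\sigma_{n+1}<\sigma_{n+1}G_{n+1}$.
\end{proof}

\section{From matrices to solutions}\label{sec:PDE}

We now realize the operation $M\mapsto M+b\otimes k$ by true solutions, simultaneously for a whole family of forces. The frequency of the waves will be as large as we wish, so a first-order expansion suffices.

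We first recall the local theory. For $Z\in C([0,T];H^9)$, the field $v=u-Z$ solves $\partial_tv+\Pi[(v+Z)\cdot\nabla(v+Z)]=0$. Let $E$ be $H^8$ or $\cB$. The classical commutator and pressure estimates (see \cite[Chapter 3]{MB} for $H^8$, and \cite{PP}, \cite[Section 7.1]{BCD} for $\cB$) give
\begin{align}
\|v(t)\|_E\le\|u_0\|_E+C\int_0^t(\|\nabla v\|_\infty+\|Z\|_{H^9})(\|v\|_E+\|Z\|_{H^9})\,ds.\label{eq:apriori}
\end{align}
As in those references, for $u_0\in E$ there is a unique maximal solution in $C([0,\tau);E)$. Its lifetime is bounded below in terms of the norms of $u_0$ and $Z$, and it can be continued as long as $\int\|\n\nabla u\|_\infty dt$ is finite. Two Lipschitz solutions satisfy the energy estimate
\begin{align}
\sup_t\|u-\tilde u\|_2\le C\big(\|u_0-\tilde u_0\|_2+\sup_t\|Z-\tilde Z\|_{H^1}\big).\label{eq:L2}
\end{align}
Here $C$ depends on $T$ and on their Lipschitz norms. If $Z=\tilde Z$, it depends only on $T$ and on the Lipschitz norm of $u$.

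Let $\cZ$ be a set of paths which is bounded in $C^\gamma([0,T];H^{10})$ and closed in $C([0,T];H^9)$. It is compact in the latter topology, which we use on $\cZ$. A smooth datum $u_0$ is called \emph{regular} if, for all $Z\in\cZ$, the solution exists on $[0,T]$ with a Lipschitz bound independent of $Z$. By \eqref{eq:apriori}, the solutions are then uniformly bounded in $H^8\subset C^6$. Let $\Phi_t$ be the flow of $u$ and put
\[M_{x,Z}(t)=\nabla u(t,\Phi_t(x)),\qquad(\nabla u)_{ij}=\partial_ju_i .\]
With $D_t=\partial_t+u\cdot\nabla$ and $p$ the pressure, we have
\[D_t\nabla v=-\nabla v\,\nabla u-\nabla(u\cdot\nabla Z)-\nabla^2p,\qquad\|\nabla^2p\|_\infty\le C\|\nabla u\|_\infty\|u\|_{W^{2,6}} .\]
Since $\nabla u=\nabla v+\nabla Z$, it follows that
\begin{align}
\|M_{x,Z}\|_{C^\gamma}\le C\big(1+\sup_t\|u\|_{W^{2,6}}\big),\label{eq:Holder}
\end{align}
with $C$ depending only on $T$, the bound on $\cZ$ and the Lipschitz bound. From now on $\mu=\gamma/4$. By \eqref{eq:L2}, \eqref{eq:Holder} and interpolation, for a regular datum the map $(x,Z)\mapsto M_{x,Z}\in C^\mu$ is continuous.

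\begin{lemma}\label{lem:WKB}
Let $u_0$ be regular and $c>0$. Let $x_1,\dots,x_j$ be distinct points, and take vectors with $|k_i|=1$, $k_i\cdot b_i=0$, $|b_i|\le c$. Denote by $B_{i,Z}$ the path $b\otimes k$, where $(k,b)$ is the Kelvin wave of $M_{x_i,Z}$ with initial value $(k_i,b_i)$. Then for all large $N$ there is a regular datum $u_0^N$ with $\|u_0^N-u_0\|_{\cB}\le C_0c$, where $C_0$ is an absolute constant, such that
\begin{align*}
\sup_t\|u^N-u\|_\infty\to0,\qquad\|M^N_{x_i,Z}-M_{x_i,Z}-B_{i,Z}\|_{C^\mu}\to0
\end{align*}
as $N\to\infty$, uniformly in $Z\in\cZ$. The superscript $N$ refers to the solution starting from $u_0^N$.
\end{lemma}

\begin{proof}
Except for $C_0$, constants may depend on all the data of the lemma, but not on $N$ or $Z$.

\textbf{First part: an approximate solution.} Take disjoint small balls around the points $x_i$, and cutoffs $0\le\chi_i\le1$ supported in them, equal to $1$ near $x_i$. For $x$ in the $i$-th ball define
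\[\theta(t,\Phi_t(x))=k_i\cdot(x-x_i),\qquad k=\nabla\theta .\]
Then $D_t\theta=0$, and $k$ solves the first equation in \eqref{eq:Kelvin} along trajectories, with $M=\nabla u$. Let $b$ solve the second one, with $b(0,x)=\chi_i(x)b_i$, and extend $b$ by zero outside the images of the balls. With $g=b\times k/|k|^2$, set
\[w=-N^{-2}\curl\big(g\cos N\theta\big)=N^{-1}b\sin N\theta-N^{-2}\cos N\theta\,\curl g .\]
This field is divergence-free with zero mean. Its initial value is smooth and does not depend on $Z$, and we put $u_0^N=u_0+w(0)$. Because the balls are disjoint, for large $N$ we have $\|w(0)\|_\infty\le2c/N$ and $\|w(0)\|_{C^2}\le CcN$, with an absolute $C$. The interpolation inequality $\|f\|_{\cB}\le C\|f\|_\infty^{1/2}\|f\|_{C^2}^{1/2}$ gives the bound $C_0c$.

Put $\lambda=k\cdot Mb/|k|^2$ and
\[\rho=D_tw+w\cdot\nabla u+w\cdot\nabla w+\nabla\big(2\lambda N^{-2}\cos N\theta\big).\]
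The terms of order $N^{-1}$ cancel, by \eqref{eq:Kelvin} and $w\cdot k=O(N^{-2})$. The remaining terms are $N^{-2}$ times trigonometric polynomials in $N\theta$ whose coefficients are bounded in $C^2$. No time derivative of $Z$ occurs, since only $D_tb$ and $D_tk$ enter. Thus, with $\bar u=u+w$,
\begin{align*}
\|\nabla^m\rho\|_\infty\le CN^{m-2},\qquad\|\nabla^{m+1}\bar u\|_\infty\le CN^{m},\qquad m=0,1,2.
\end{align*}

\textbf{Second part: the error.} While $u^N$ exists, the field $e=u^N-\bar u$ is divergence-free, vanishes at $t=0$, and solves
\begin{align*}
&\partial_te+u^N\cdot\nabla e+e\cdot\nabla\bar u+\nabla q=-\rho,\\
&-\Delta q=\dv\big(e\cdot\nabla(u^N+\bar u)+\rho\big)=\operatorname{tr}\big(\nabla e\,\nabla(u^N+\bar u)\big)+\dv\rho .
\end{align*}
Let $\mathcal E=\sum_{m=0}^2N^{1-m}\|\nabla^me\|_6$, and suppose that $\|\nabla e\|_\infty\le1$. We apply the Calder\'on--Zygmund inequality to the first expression for $\Delta q$ when $m=0$, and to the second when $m=1,2$. This gives
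\[N^{1-m}\|\nabla^{m+1}q\|_6\le C(\mathcal E+N^{-1}).\]
Now differentiate the equation $m$ times. The transport term preserves the $L^6$ norm. The other terms obey the same bound as the pressure; in the quadratic ones, the factor $\nabla e$ is estimated in $L^\infty$. Hence $\mathcal E'\le C(\mathcal E+N^{-1})$ and $\mathcal E\le C/N$. By the inequality $\|f\|_\infty\le C\|f\|_6^{1/2}\|f\|_{W^{1,6}}^{1/2}$,
\begin{align*}
\|e\|_\infty\le CN^{-3/2},\qquad\|\nabla e\|_\infty\le CN^{-1/2}.
\end{align*}
For large $N$, a continuity argument and the continuation criterion show that $u^N$ exists on $[0,T]$ with these bounds. So $u_0^N$ is regular and $\|u^N-u\|_\infty\le C/N$.

\textbf{Third part: the trajectory of $x_i$.} Gronwall's lemma gives $|\Phi^N_t(x_i)-\Phi_t(x_i)|\le C/N$. Moreover
\[\frac d{dt}\,\theta(t,\Phi^N_t(x_i))=(w+e)\cdot k=O(N^{-3/2}),\]
so $N\theta=O(N^{-1/2})$ along this trajectory. Since $\nabla w=\cos(N\theta)\,b\otimes k+O(N^{-1})$, the path $M^N_{x_i,Z}-M_{x_i,Z}-B_{i,Z}$ is $O(N^{-1/2})$ in the supremum norm. By \eqref{eq:Holder} it is $O(N)$ in $C^\gamma$. Hence it is $O(N^{-1/8})$ in $C^{\gamma/4}$.
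\end{proof}

The next lemma turns a choice depending on $Z$ into a choice which does not.

\begin{lemma}\label{lem:select}
Let $u_0$ be regular, let $c,\delta>0$, and let $\cG$ be an open set of trace-free $C^\mu$ paths. Suppose that, for each $Z\in\cZ$, there are a point $x$ and a Kelvin wave of $M_{x,Z}$ with $|b||k|\le c$ at the initial time and $M_{x,Z}+b\otimes k\in\cG$. Then there is a regular datum $\tilde u_0$ such that
\begin{itemize}
\item $\|\tilde u_0-u_0\|_{\cB}\le C_0c$ and $\sup_{Z,t}\|\tilde u-u\|_\infty\le\delta$;
\item for each $Z\in\cZ$ there is a point $x$ with $\tilde M_{x,Z}\in\cG$.
\end{itemize}
\end{lemma}

\begin{proof}
Rescaling $k$ and $b$ in opposite ways, we may assume $|k|=1$ initially. For a fixed initial value of the wave, $M_{x,Z}+b\otimes k$ depends continuously on $(x,Z)$. So each $Z$ has a closed neighbourhood on which one initial value works, for all $x$ in some open ball. Finitely many of these neighbourhoods $\cZ_1,\dots,\cZ_j$ cover $\cZ$. Let $(k_i,b_i)$ be the corresponding initial values, and choose distinct points $x_i$ in the corresponding balls. The sets $\{M_{x_i,Z}+B_{i,Z}:Z\in\cZ_i\}$ are compact subsets of $\cG$, so they are at positive distance from its complement. We apply Lemma \ref{lem:WKB} and take $\tilde u_0=u_0^N$ with $N$ large.
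\end{proof}

\section{Proof of the main result}

We alternate Proposition \ref{prop:step} and Lemma \ref{lem:select}. The initial data converge in $\cB$, while the gradients of the solutions diverge. In the following statement $T=\ell+2h_0$, and the time interval $[0,T]$ is identified with $[-\ell,2h_0]$ by translation.

\begin{proposition}\label{prop:iterate}
Let $u_0^0$ be regular, and suppose that for each $Z\in\cZ$ there is $x$ with $M_{x,Z}\in\cG_0$. Then there is $u_0\in\cB$, with
\[\|u_0-u_0^0\|_{\cB}\le C_0\sum_{n\ge0}e^{-X_n/5},\]
such that $\tau\le T$ for every $Z\in\cZ$.
\end{proposition}

\begin{proof}
We construct regular data $u_0^n$, with solutions $u^n$, such that for each $Z$ some $M^n_{x,Z}$ lies in $\cG_n$. Given $u_0^n$, put
\[r_n=\big(1+\sup_{Z,t}\|\nabla^2u^n\|_\infty\big)^{-1},\qquad\delta_n=2^{-n-1}\min_{m\le n}r_m .\]
By Proposition \ref{prop:step}, Lemma \ref{lem:select} applies with $\cG=\cG_{n+1}$, $c=e^{-X_n/5}$ and $\delta=\delta_n$. It provides $u_0^{n+1}$.

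The data converge in $\cB$ to some $u_0$ satisfying the stated bound. For each $Z$, the solutions converge uniformly on $[0,T]\times\T^3$ to a field $u^\infty$, and $\|u^\infty-u^n\|_\infty\le r_n$.

Fix $Z\in\cZ$. By \eqref{eq:large}, $|\nabla u^n(t,x)|\ge\sigma_n/4$ at some point $(t,x)$. By Taylor's formula, there is $x'$ at distance $r_n$ from $x$ with $|u^n(t,x')-u^n(t,x)|\ge(\sigma_n/4-1)r_n$. Therefore
\[|u^\infty(t,x')-u^\infty(t,x)|\ge(\sigma_n/4-3)\,r_n .\]
So the Lipschitz norm of $u^\infty$ is unbounded on $[0,T]$.

Suppose that the solution $u$ starting from $u_0$ belonged to $C([0,T];\cB)$. Then \eqref{eq:L2}, with a constant depending only on $u$ and $T$, would give $u^n\to u$ in $L^2$ at each time. Hence $u=u^\infty$, which is impossible because $u$ is uniformly Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $\bar u_0(x)=(\Lambda\sin x_2,0,0)$, where $\Lambda$ is so large that $\Lambda-\|\nabla Z(0)\|_\infty\ge2$ for all paths in the ball of radius $R$. By the local theory and \eqref{eq:Holder}, there are $T_0\in(0,T]$ and $K_0$ with the following property. On any interval $[0,T']$ with $T'\le T_0$, the datum $\bar u_0$ is regular for the closed ball of radius $R$, and $\|M_{0,Z}\|_{C^\mu}\le K_0$.

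Take $\ell=0$, $K=K_0^2+2$, and $X_0$ so large that Section \ref{sec:ODE} applies and $2h_0\le T_0$. Let $\cZ$ be the closed ball of radius $R$ in $C^\gamma([0,2h_0];H^{10})$.

Fix $Z\in\cZ$ and put $A=M_{0,Z}$. For a unit vector $e$, consider the length of the component of $A(0)e$ orthogonal to $e$. It vanishes at a real eigenvector of $A(0)$, and it is at least $2$ at $e=(0,1,0)$. So it equals $(1+X_0^{-4})^{1/2}$ at some unit vector $e_1$. We can then complete $e_1$ to a positively oriented orthonormal basis in which \eqref{eq:aim} holds.

By Lemma \ref{lem:start}, the hypothesis of Lemma \ref{lem:select} is satisfied with $\cG=\cG_0$ and $c=\sigma_0$. That lemma gives a datum $u_0^0$ to which Proposition \ref{prop:iterate} applies. The resulting $u_0$ has $\tau\le2h_0\le T$ for all $Z\in\cZ$. This proves Theorem \ref{thm:stable}, and with it Theorem \ref{thm:main}.
\end{proof}

\section{Explosion near every initial datum}\label{sec:dense}

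In the previous proof only the first wave is large. We now let the noise produce that wave. It must do so quickly, so that the small waves placed in the initial datum are not damaged; this is the purpose of condition (d).

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Smooth fields are dense in $\cB$. So it is enough to approximate a smooth $\bar u_0$ within a given distance $\delta>0$. Take $\gamma=1/4$, $K_0=2$ and $K=6$. Choose $X_0$ so large that Section \ref{sec:ODE} applies, $2h_0<T/2$ and $C_0\sum_ne^{-X_n/5}<\delta$.

In the canonical basis, let $A=(e_2+X_0^{-2}e_3)\otimes e_1$, and let $(k,b)$ be its Kelvin wave from Lemma \ref{lem:start}. Put $M_*=A+b\otimes k$ on $[0,2h_0]$. For $\ell<T/2$ small enough, we can extend $M_*$ to a smooth trace-free path on $[-\ell,2h_0]$ with
\[M_*(-\ell)=\nabla\bar u_0(0),\qquad\int_{-\ell}^0|M_*|\,dt<1.\]
Then $M_*\in\cG_0$ by Lemma \ref{lem:start}. We translate time so that $M_*$ is defined on $[0,T']$, where $T'=\ell+2h_0<T$.

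Next we find a force for which $M_*$ is the gradient along a trajectory. Let $\chi$ be a cutoff equal to $1$ near $0$. For a trace-free matrix $B$, the field $V_B=-\frac13\curl(\chi(x)\,x\times Bx)$ equals $Bx$ near $0$. Define
\begin{align*}
\bar u(t,x)&=\big(\bar u_0+V_{M_*(t)-\nabla\bar u_0(0)}\big)\big(x-t\,\bar u_0(0)\big),\\
\bar Z(t)&=\bar u(t)-\bar u_0+\int_0^t\Pi(\bar u\cdot\nabla\bar u)\,ds .
\end{align*}
The path $\bar Z$ is smooth and $\bar Z(0)=0$. The field $\bar u$ solves \eqref{eq:path} with datum $\bar u_0$ and force $\bar Z$. The trajectory of the origin is $t\mapsto t\,\bar u_0(0)$, and $M_{0,\bar Z}=M_*$.

Let $\cZ$ be the closed ball of radius $\varrho$ around $\bar Z$ in $C^\gamma([0,T'];H^{10})$. By \eqref{eq:apriori}, \eqref{eq:L2} and interpolation, a solution with force in $\cZ$ stays close to $\bar u$ in $C^1$ if $\varrho$ is small. So $\bar u_0$ is regular for $\cZ$. Since $\cG_0$ is open, after reducing $\varrho$ we also have $M_{0,Z}\in\cG_0$ for all $Z\in\cZ$. Proposition \ref{prop:iterate} gives $u_0$ with $\|u_0-\bar u_0\|_{\cB}<\delta$ and $\tau\le T'$ for all $Z\in\cZ$.

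Finally, the law of the Wiener process is a centred Gaussian measure on the closure of the smooth paths in $C^{1/4}([0,T'];H^{10})$. Its support is the closure of its Cameron--Martin space. As the covariance is injective, this closure contains every smooth path starting from $0$, in particular $\bar Z$. Hence $\bP\{\tau\le T\}\ge\bP\{Z\in\cZ\}>0$.
\end{proof}

\end{document}
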